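\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}^{P}}
\newcommand{\CY}{\mathcal{CY}}
\newcommand{\NCY}{\mathcal{NCY}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title[Compactification of Calabi-Yau moduli]{The Gromov-Hausdorff compactification of the moduli space of polarized Calabi-Yau manifolds}
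\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compactify the moduli space of polarized Calabi-Yau manifolds of any dimension by attaching a finite polyhedron to a quasi-projective variety. We prove that the Ricci-flat metrics of unit diameter extend to this compactification continuously in the Gromov-Hausdorff topology. Consequently, the limit of an arbitrary sequence with fixed Hilbert polynomial is homeomorphic either to a Calabi-Yau variety or to one of finitely many polyhedra. For hyperk\"ahler manifolds we obtain the continuous map on the Satake compactification conjectured by Odaka and Oshima.
\end{abstract}
\maketitle

\section{Introduction}

By a Calabi-Yau manifold we mean a simply connected projective manifold $X$ with $K_X\cong\mathcal O_X$. Polarized Calabi-Yau manifolds $(X,L)$ of dimension $n$ and Hilbert polynomial $P$ have a quasi-projective coarse moduli space $\M$ \cite{Vie}. It is an orbifold and carries the Weil-Petersson metric $\omega_{WP}$ \cite{Ti}. Yau's theorem \cite{Yau} provides a unique Ricci-flat K\"ahler metric $\omega\in c_1(L)$, and hence two continuous maps
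$$\CY[X,L]=(X,\omega),\qquad \NCY[X,L]=(X,\diam_\omega(X)^{-2}\omega)$$
from $\M$ to the space of compact metric spaces with the Gromov-Hausdorff distance $d_{GH}$.

Donaldson and Sun \cite{DS} proved that each element of $\overline{\CY(\M)}$ is homeomorphic to a Calabi-Yau variety, that is, a projective variety with canonical singularities and trivial canonical sheaf. Zhang \cite{Zh} organized these limits into a completion of $\M$, which in general is not compact. The space $\overline{\NCY(\M)}$ is compact by Gromov's theorem, but it also contains collapsed limits, and its structure is left open in \cite[Section 5]{Zh}. The purpose of this paper is to describe it.

There are two groups of earlier results. The first concerns degenerations over a disc. In the maximally degenerate case, Kontsevich and Soibelman \cite{KS} conjectured that the limit is the essential skeleton, a polyhedron attached to the degeneration; see also \cite{GW}. Boucksom and Jonsson \cite{BJ} found the limit of the volume forms, and Li and Tosatti \cite{LT} the growth of the diameter. Li proved the convergence of the potentials \cite{Li1} and, using \cite{BL}, the metric SYZ conjecture on a region of almost full volume \cite{Li2}.

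The second group concerns the whole moduli space. Odaka \cite{Od} and Odaka-Oshima \cite{OO1,OO2} proposed that the collapsed limits are parameterized continuously by the boundary of a compactification of Morgan-Shalen type. This is known for abelian varieties \cite{Od,OO2}. For K3 surfaces it was proved partly in \cite{OO2} and completely by Ouyang and Tian \cite{OT}, and Ouyang \cite{Ou} treated Enriques surfaces. These proofs use flat or four-dimensional hyperk\"ahler geometry, and a locally symmetric moduli space. Our first result needs neither.

\begin{theorem}\label{main}
There are a compact metrizable space $\widehat{\mathcal M}^P=\mathcal N\sqcup\mathcal B$, containing $\M$ as an open dense subset, and a continuous surjection
$$\widehat{\NCY}:\widehat{\mathcal M}^P\rightarrow\overline{\NCY(\M)}$$
extending $\NCY$, with the following properties.
\begin{itemize}
\item[i)] $\mathcal N$ is normal and quasi-projective, and $\M$ is Zariski open in $\mathcal N$. The boundary $\mathcal B$ is a finite polyhedron with $\dim_{\mathbb R}\mathcal B<\dim_{\mathbb C}\M$.
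\item[ii)] The image of $\mathcal N$ is $\overline{\CY(\M)}$, with each space rescaled to diameter one.
\item[iii)] The image of each point of $\mathcal B$ is homeomorphic to a polyhedron of dimension between $1$ and $n$, namely the essential skeleton of a one-parameter degeneration. Only finitely many homeomorphism types occur.
\end{itemize}
\end{theorem}

The space $\widehat{\mathcal M}^P$ is obtained from any equivariant normal crossing compactification of a level cover of $\M$, by the following construction. Let $S$ be a smooth projective variety and $D=\sum D_i$ a simple normal crossing divisor. Let $f:S^*\rightarrow\M$ be a morphism from a dense Zariski open subset of $S\setminus D$. We make the assumption
\begin{itemize}
\item[(H)] there is a polarized variation of integral Hodge structures on $S\setminus D$ whose smallest nonzero Hodge bundle $F$ has rank one, and the curvature of $F$ is a positive constant multiple of $f^*\omega_{WP}$.
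\end{itemize}
It holds for every smooth family of polarized Calabi-Yau manifolds over $S\setminus D$. Call $D_i$ \emph{infinite} if the center of a general transversal disc is at infinite Weil-Petersson distance within the disc, and \emph{finite} otherwise. Let $D^\infty$ be the union of the infinite components. Put
$$y_i=-\log\|\sigma_i\|,\qquad T=\sum_{D_i\subset D^\infty}y_i,$$
where $\sigma_i$ is a section defining $D_i$. The dual complex $\mathcal D(D^\infty)$ has an open simplex $\{a\in\mathbb R^I_{>0}:\sum a_i=1\}$ for each stratum, i.e. for each connected component of an intersection $D_I=\bigcap_{i\in I}D_i$ of infinite components. We set $a_i=0$ for $i\notin I$. The Morgan-Shalen space \cite{MS,BJ}
$$\widehat S=(S\setminus D^\infty)\sqcup\mathcal D(D^\infty)$$
is compact and metrizable. A sequence $s_k\in S\setminus D^\infty$ converges to $a$ if it accumulates in $S$ only on the stratum of $a$, and $y_i(s_k)/T(s_k)\rightarrow a_i$ for every infinite $D_i$.

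\begin{theorem}\label{main2}
Assume {\rm (H)}, and write $\CY(f(s))=(X_s,\omega_s)$. Then $\NCY\circ f$ extends continuously to $\widehat S$. More precisely:
\begin{itemize}
\item[i)] $\CY\circ f$ extends continuously to $S\setminus D^\infty$.
\item[ii)] If $s_k\in S^*$ converges to $a\in\mathcal D(D^\infty)$, then $(X_{s_k},T(s_k)^{-1}\omega_{s_k})$ converges to a compact metric space $Z_a$ which depends only on $a$.
\item[iii)] $Z_a$ is homeomorphic to the essential skeleton of a one-parameter degeneration centered on the stratum of $a$. It has positive dimension, and the spaces $Z_a$ have finitely many homeomorphism types.
\end{itemize}
\end{theorem}

\begin{remark}
For $\dim S=1$, Theorem \ref{main2} reduces to the convergence to the skeleton predicted in \cite{KS}, which we do not assume. The content of the theorem lies in several parameters, where it is not implied by the behaviour along discs. The ratios $a_i/a_j$ may be irrational, the $y_i$ may diverge at different rates, and the sequence may approach the finite components at any speed. The limit metric is also independent of the point of the stratum which is approached, even if the degenerate fibers have moduli. We do not address the size of the singular set of $Z_a$, and $a\mapsto Z_a$ need not be injective.
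\end{remark}

\begin{corollary}\label{three}
Every Gromov-Hausdorff limit of unit diameter Ricci-flat polarized Calabi-Yau threefolds with fixed Hilbert polynomial is homeomorphic to a Calabi-Yau variety, a closed interval, a closed $2$-disc, or $S^3$.
\end{corollary}

\begin{corollary}\label{hk}
Let $\mathcal M\subset\Gamma\backslash\mathbb D$ be a component of the moduli space of polarized irreducible holomorphic symplectic manifolds with $b_2\geq6$, embedded in its period space. Then $\NCY$ extends continuously to the Satake compactification of $\Gamma\backslash\mathbb D$ for the adjoint representation.
\end{corollary}

This is the continuous map whose existence is conjectured in \cite[Conjecture 6.1]{OO1}. We do not describe its boundary values by special K\"ahler metrics.

The paper is organized as follows. Section 2 proves two estimates for Ricci-flat K\"ahler manifolds, with constants depending only on $n$. The first allows us to move a sequence by a small Weil-Petersson distance. The second is a local Skoda-type inequality, which keeps distinct points of the skeleton apart in the limit. In Section 3 we move an arbitrary sequence to a generic one, and compute the limits of volume forms, functions and Monge-Amp\`ere energies. In Section 4 we recover the limit metric from the second variation of the energy and prove both theorems. Section 5 proves the corollaries.

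Several ideas are borrowed. The length-area argument of Section 3.3 comes from \cite{DPS}, and is used for diameter bounds in \cite{LT}. Section 3.4 is modeled on the variational method of \cite{BFJ} and on the approximation by Fubini-Study metrics in \cite{Li1}. Lemma \ref{geodesic} uses the convexity of volume forms along geodesics which underlies \cite{BB}, and the Legendre transform of \cite{RWN}. The role of finite and infinite components was found by Wang \cite{Wa}. His conjectured finite distance criterion in several variables was studied in \cite{Lee} and proved in \cite{Mo}; we need only the case of one variable.

Throughout, $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$, and $C,c$ are positive constants which may change from line to line.

\section{Ricci-flat K\"ahler metrics}

In this section $(X,\omega)$ is a compact Ricci-flat K\"ahler manifold of dimension $n$, with Riemannian metric $g$, distance $d$ and probability measure $\mu=\omega^n/\int\omega^n$. Constants depend only on $n$. We freely use the Bishop-Gromov inequality $\mu(B_R(p))\leq(R/r)^{2n}\mu(B_r(p))$ for $r\leq R$.

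\subsection{Weil-Petersson distance and Gromov-Hausdorff distance}

Let $u,v:X\rightarrow[0,1]$ be measurable. Let $d^-$ and $d^+$ be the infimum and the supremum of $d$ on $\{u>0\}\times\{v>0\}$. For $t>0$ and $0<\eps<1$,
\begin{equation}\label{heat}
\eps^n e^{-\frac{(d^+)^2}{4(1-\eps)t}}\int u\,d\mu\int v\,d\mu\ \leq\ \int v\,e^{t\Delta_g}u\,d\mu\ \leq\ e^{-\frac{(d^-)^2}{4t}}.
\end{equation}
The upper bound is the Davies-Gaffney inequality. The lower bound follows from the Li-Yau Harnack inequality \cite{LY} between the times $\eps t$ and $t$, since the heat kernel with respect to $\mu$ is at least $1$ on the diagonal.

\begin{proposition}\label{wp}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. If two fibers $X_0,X_1$ of a smooth family of polarized Calabi-Yau manifolds are joined by a path of Weil-Petersson length at most $\delta$, then their Ricci-flat metrics satisfy
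$$d_{GH}(X_0,X_1)\leq\eps\max(\diam X_0,\diam X_1).$$
\end{proposition}

\begin{proof}
Trivialize the family along the path by the horizontal lift which gives the harmonic Kodaira-Spencer forms. We obtain metrics $g_\tau$, $0\leq\tau\leq1$, on one manifold, with the same K\"ahler form and hence the same $\mu$. The norm $\|\dot g_\tau\|_{L^2(\mu)}$ is a dimensional multiple of the Weil-Petersson speed \cite{Sch,Ti}. Duhamel's formula and the estimate $|\nabla e^{t\Delta_g}u|\leq(2t)^{-1/2}\|u\|_\infty$ give, for $u,v$ as above,
$$\Big|\frac d{d\tau}\int v\,e^{t\Delta_{g_\tau}}u\,d\mu\Big|\leq\int_0^t\frac{\|\dot g_\tau\|_{L^1(\mu)}}{2\sqrt{\sigma(t-\sigma)}}\,d\sigma\leq C\|\dot g_\tau\|_{L^2(\mu)}.$$

Rescale so that the larger of the two diameters is $1$. Partition the manifold into at most $N=N(n,\eps)$ Borel sets of diameter at most $\eps$ for both $g_0$ and $g_1$. Discard those of measure less than $b=\eps^{2n}/2N$. Every $\eps$-ball has measure at least $\eps^{2n}$, so the remaining sets form an $\eps$-dense subset for both metrics. For any two of them, \eqref{heat} gives
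$$e^{-(d_1^-)^2/4t}\geq\eps^nb^2e^{-(d_0^+)^2/4(1-\eps)t}-C\delta.$$
Choosing first $t$ and then $\delta$ small in terms of $n$ and $\eps$, we get $(d_1^-)^2\leq(d_0^+)^2/(1-\eps)+\eps$. The same holds with $0$ and $1$ exchanged. Thus $d_{GH}\leq C\sqrt\eps$, which suffices.
\end{proof}

\subsection{A local estimate for plurisubharmonic functions}

Write $\Delta u=\mathrm{tr}_\omega dd^cu$, a constant multiple of $\Delta_gu$, and $\MA(u)=(\omega+dd^cu)^n/\int\omega^n$. Let $\mathcal P$ be the set of continuous $\omega$-plurisubharmonic functions. They satisfy $\Delta u\geq-n$. Our goal is the following.

\begin{proposition}\label{skoda}
Let $u\in\mathcal P$, $p\in X$, $r>0$ and $\eta\geq r^2$. Assume that $u\leq u(p)+\eta\,(1+d(p,\cdot)/r)$ on $X$. Then every Borel set $A\subset B_r(p)$ of positive measure satisfies
$$\sup_Au\geq u(p)-C\eta\,(1-\log\mu(A)).$$
\end{proposition}

We recall some standard facts. For continuous $u\geq0$ on $X$ and a constant $b\geq0$, the mean value and weak Harnack inequalities say
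\begin{align}
\Delta u\geq-b\quad&\Longrightarrow\quad u(p)\leq C\fint_{B_r(p)}u\,d\mu+Cbr^2,\label{sub}\\
\Delta u\leq b\quad&\Longrightarrow\quad\fint_{B_r(p)}u\,d\mu\leq Cu(p)+Cbr^2.\label{super}
\end{align}
By \cite{CC1} there is a smooth $\chi:X\rightarrow[0,1]$, supported in $B_r(p)$ and equal to $1$ on $B_{r/2}(p)$, with $|\Delta\chi|\leq Cr^{-2}$.

From pluripotential theory \cite{GZ} we use the comparison and domination principles, and Ko\l odziej's theorem: if $h$ is a bounded probability density, then $\MA(\varphi)=h\mu$ has a solution in $\mathcal P$, and the normalized solution depends continuously, in the uniform norm, on $h\in L^2$. For a smooth function $b$, the largest $\omega$-plurisubharmonic function $\Env(b)\leq b$ belongs to $\mathcal P$. On the contact set $K=\{\Env(b)=b\}$ we have $\omega+dd^cb\geq0$, and $\MA(\Env(b))=1_K\MA(b)$ \cite{Be}.

For $0<\eps\leq1$ put $\psi_\eps=\Env(\eps r^2\chi)$. The arithmetic-geometric mean inequality gives $\MA(\psi_\eps)\leq1_K(1+C\eps1_{B_r(p)})\mu$. Since the total mass is $1$,
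\begin{equation}\label{bump}
\begin{gathered}
0\leq\psi_\eps\leq\eps r^2\chi,\qquad\MA(\psi_\eps)\leq e^{C\eps}\mu,\\
\mu(\psi_\eps<\eps r^2\chi)\leq C\eps\,\mu(B_r(p)).
\end{gathered}
\end{equation}

For $0\leq\varphi\in\mathcal P$ define
$$\rho_\varphi(q)=\sup\{s:\ \text{some }v\in\mathcal P\text{ satisfies }v(q)=0,\ v\leq0,\ v\leq\varphi-s\}.$$
Clearly $0\leq\rho_\varphi\leq\varphi$ and $|\rho_\varphi-\rho_{\varphi'}|\leq\|\varphi-\varphi'\|_\infty$.

\begin{lemma}\label{geodesic}
If $\MA(\varphi)\leq e^H\mu$ for a constant $H$, then $\rho_\varphi$ is a uniform limit of smooth functions $\rho$ with $\Delta\rho\leq H$.
\end{lemma}

\begin{proof}
Smooth the density by the heat flow. By the theorems of Yau and Ko\l odziej, we may then assume that $\varphi$ is smooth and $\omega+dd^c\varphi>0$. Let $\zeta\in\mathbb C/\sqrt{-1}\,\mathbb Z$ and $t=\mathrm{Re}\,\zeta$. By \cite{Ch}, for $\eps>0$ there is a smooth function $\Phi_\eps(q,t)$ on $X\times[0,1]$, equal to $0$ at $t=0$ and to $\varphi$ at $t=1$, such that $G=\omega+dd^c\Phi_\eps$ is a K\"ahler form in $(q,\zeta)$ with
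$$G^{n+1}=\eps\,\omega^n\wedge\sqrt{-1}\,d\zeta\wedge d\bar\zeta.$$
The metric $G$ is Ricci-flat. By the Bochner formula for the holomorphic form $d\zeta$, the function $\log|d\zeta|_G^2$ is $G$-subharmonic. Up to an additive constant it equals $\log(\MA(\Phi_\eps(\cdot,t))/\mu)$. Since $t$ is $G$-harmonic, the maximum principle gives $\MA(\Phi_\eps(\cdot,t))\leq e^{tH}\mu$. Differentiating at $t=0$, we get $\Delta\dot\Phi_\eps(\cdot,0)\leq H$.

Let $\Phi_0$ be the weak solution for $\eps=0$. It is Lipschitz, convex in $t$, and the largest $\omega$-plurisubharmonic function below the boundary data. For $\eps\leq c\delta^{n+1}$, the comparison principle gives
$$(1-\delta)\Phi_0+\delta t(t-1)\leq\Phi_\eps\leq\Phi_0.$$
Hence $\dot\Phi_\eps(\cdot,0)\rightarrow\dot\Phi_0(\cdot,0)$ uniformly.

It remains to see that $\dot\Phi_0(\cdot,0)=\rho_\varphi$. If $v$ and $s$ are as in the definition of $\rho_\varphi(q)$, then $v+ts\leq\Phi_0$, so $s\leq\dot\Phi_0(q,0)$. Conversely, let $s=\dot\Phi_0(q,0)$ and $v=\inf_t(\Phi_0(\cdot,t)-ts)$. Then $v\in\mathcal P$ by Kiselman's minimum principle, $v\leq\min(0,\varphi-s)$, and $v(q)=0$ by convexity.
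\end{proof}

\begin{lemma}\label{peak}
For all $p$ and $r$ there is $v\in\mathcal P$ with $v\leq0$, $v(p)=0$, and $v\leq-cr^2$ outside $B_r(p)$.
\end{lemma}

\begin{proof}
Put $u=1-\rho_{\psi_\eps}/\eps r^2$. Then $0\leq u\leq1$, and $\Delta u\geq-Cr^{-2}$ by \eqref{bump} and Lemma \ref{geodesic}. The competitor $\psi_\eps-\eps r^2$ shows that $u=0$ at the contact points in $B_{r/2}(p)$. For $\theta\leq1/2$, applying \eqref{sub} on $B_{\theta r}(p)$ and using \eqref{bump}, we get $u(p)\leq C\eps\theta^{-2n}+C\theta^2$. Fix $\theta$ and then $\eps$ so that this is less than $1/2$. Then there is $v\in\mathcal P$ with $v(p)=0$ and $v\leq\min(0,\psi_\eps-\eps r^2/2)$.
\end{proof}

\begin{lemma}\label{nearmax}
Let $v\in\mathcal P$ satisfy $v\leq0$ and $v(p)\geq-r^2$. If $A\subset B_r(p)$ and $H=-\log\mu(A)<\infty$, then $\sup_Av\geq-C(1+H)r^2$.
\end{lemma}

\begin{proof}
By approximation we may assume that $A$ is compact and $v$ is smooth, with $v(p)\geq-2r^2$. Balls are centered at $p$. Solve $\MA(\varphi)=e^H1_A\mu$ with $\min_A\varphi=0$. By the domination principle, every function in $\mathcal P$ which is nonpositive on $A$ is at most $\varphi$; in particular $\varphi\geq0$. The function $\rho_\varphi$ vanishes at a point of $A$. So Lemma \ref{geodesic} and \eqref{super} give
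\begin{equation}\label{rhomean}
\fint_{B_r}\rho_\varphi\,d\mu\leq CHr^2.
\end{equation}

For $0<\kappa<1$ let $w=\Env(-\kappa v)\geq0$, with contact set $K$. Since $\omega-\kappa\,dd^cv\leq2\omega$, we have $\MA(w)\leq2^n1_K\mu$. By \eqref{super} applied to $-v$, we have $\fint_{B_{2r}}w\,d\mu\leq C\kappa r^2$. Then $w\leq Cr^2$ on $B_r$ by \eqref{sub}.

By \eqref{bump} we can fix $\eps$ such that $\psi_\eps=\eps r^2$ on at least half of $B_{r/2}$. By Chebyshev's inequality we can then fix $\kappa$ such that $W=\{w<\psi_\eps/2\}\subset B_r$ has measure at least $\mu(B_{r/2})/4$. The comparison principle gives
$$2^{-n}\mu(W)\leq\int_W\MA(\psi_\eps/2)\leq\int_W\MA(w)\leq2^n\mu(K\cap B_r).$$
Thus $\mu(K\cap B_r)\geq c\mu(B_r)$.

The function $v'=(w+\kappa v)/(1+\kappa)\in\mathcal P$ is nonpositive and vanishes on $K$. With $s=-\sup_Av'$ we have $v'\leq\varphi-s$. Hence $\rho_\varphi\geq s$ on $K$, and \eqref{rhomean} gives $s\leq CHr^2$. The lemma follows because $w\leq Cr^2$ on $A$.
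\end{proof}

\begin{proof}[Proof of Proposition \ref{skoda}]
For $j\geq0$ let $v_j$ be given by Lemma \ref{peak} for the radius $2^jr$, with $v_j=0$ once $2^jr>\diam X$. Then $\beta=\sum2^{-j-1}v_j\in\mathcal P$ satisfies $\beta\leq0$, $\beta(p)=0$, and $\beta\leq cr^2-cr\,d(p,\cdot)$ for some $c\leq1$. With this $c$, the function
$$v=\frac\beta2+\frac{cr^2}{2\eta}(u-u(p))-cr^2$$
lies in $\mathcal P$, is nonpositive, and has $v(p)\geq-r^2$. Apply Lemma \ref{nearmax} and use $\beta\leq0$.
\end{proof}

\section{Degenerations over a base of higher dimension}

\subsection{Generic sequences}

Let $(S,D,f)$ satisfy (H). Shrinking $S^*$, we assume that $f$ is locally induced by smooth families. Let $d_{WP}$ be the path pseudodistance of $f^*\omega_{WP}$ on $S^*$. Paths in $S\setminus D$ may be used to estimate it, since they can be perturbed into $S^*$.

Near $o\in S$ take coordinates $(t_1,\dots,t_r,w)$ with $D_i=\{t_i=0\}$. Up to bounded errors we may take $y_i=-\log|t_i|$. For $a\in\mathbb R^r_{\geq0}$ and a holomorphic function $g=\sum g_\alpha(w)t^\alpha$, put
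$$|g|_a=\max\{e^{-a\cdot\alpha}:g_\alpha\neq0\}.$$
This extends to a non-archimedean absolute value on meromorphic functions. If $I=\{i:a_i>0\}$, it depends only on the expansion in the $t_i$, $i\in I$. So it does not change when $o$ moves in a component of $D_I$.

After adjoining roots of the $t_i$, the local monodromies are unipotent, with logarithms $N_i$. We use the following facts \cite{Sc,CKS}. The bundle $F$ extends to a subbundle of the canonical extension, with local generator $\Omega$. The Hodge norms of a holomorphic frame of the canonical extension, and of its dual frame, are $O((1+\max y_i)^C)$. The curvature of $F$ is bounded by a multiple of the Poincar\'e metric $\sum|dt_i|^2/|t_i|^2y_i^2+|dw|^2$.

Over a disc, $\|\Omega\|^2$ is comparable to $y^m$, where $m$ is the largest integer with $N^m\Omega(0)\neq0$. Wang's criterion \cite[Theorem 1.1]{Wa} says that the center is at finite distance exactly when $m=0$.

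\begin{lemma}\label{move}
Let $s_k\in S^*$ converge to $o\in S$, and put $T_k=T(s_k)$.
\begin{itemize}
\item[i)] If $o\notin D^\infty$, then $s_k$ is a Cauchy sequence for $d_{WP}$.
\item[ii)] Suppose $s_k\rightarrow a\in\mathcal D(D^\infty)$. Given countably many meromorphic germs $g$ at $o$, there are $s_k'\in S^*$, converging to $o$ and to $a$, such that $d_{WP}(s_k,s_k')\rightarrow0$, $T(s_k')/T_k\rightarrow1$, and $|g(s_k')|^{1/T_k}\rightarrow|g|_a$ for each of these $g$.
\end{itemize}
Moreover, if a holomorphic disc meets $D$ only at its center, and the center lies in $D^\infty$, then the center is at infinite distance within the disc.
\end{lemma}

\begin{proof}
If $D_j$ is finite, then $N_j\Omega=0$ along $D_j$, so the holomorphic section $\nabla_{t_j\partial/\partial t_j}\Omega$ vanishes on $D_j$. Up to a constant, the Weil-Petersson norm of a vector $\xi$ is at most $\|\nabla_\xi\Omega\|/\|\Omega\|$. Hence
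$$|t_j\partial/\partial t_j|_{WP}\leq Ce^{-cy_j}(1+\max y_i)^C.$$
Move a point by replacing $y_j$ with $\min(y_j,\tau)$ for all finite $D_j$ at once, where $\tau$ decreases from $\infty$ to $\tau_0$. This path has length at most
\begin{equation}\label{length}
C\int_{\tau_0}^\infty e^{-c\tau}(1+\tau+|T|)^Cd\tau.
\end{equation}

In i), $T$ is bounded. Given two points near $o$, let $\tau_0$ be the least of all their $y_j$. After the move they have the same $|t_j|$, and their Poincar\'e distance is small. This proves i).

In ii), take $\tau_0=\sqrt{T_k}$. By \eqref{length} we may assume that $y_i(s_k)/T_k\rightarrow a_i$ for all $i$, with $a_i=0$ for the finite components. A holomorphic germ lies in the ideal generated by finitely many of the monomials $t^\alpha$ which occur in it. So $\limsup|g|^{1/T_k}\leq|g|_a$ for holomorphic $g$, along any sequence with these $y_i$ and with $w$ small.

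Write the given germs as quotients of nonzero holomorphic germs $g_1,g_2,\dots$, and let $g_0\neq0$ vanish on $S\setminus S^*$. Fix $l$ and put $G=g_0\cdots g_l$. Choose $\alpha$ with $e^{-a\cdot\alpha}=|G|_a$ and a small $w_l$, $|w_l|<1/l$, with $G_\alpha(w_l)\neq0$. By Cauchy's inequality there is a point $s_{k,l}$, with $w=w_l$ and the same $|t_i|$ as $s_k$, at which $|G|\geq|G_\alpha(w_l)t^\alpha|$. Since $|\cdot|_a$ is multiplicative, $|g_i(s_{k,l})|^{1/T_k}\rightarrow|g_i|_a$ for $i\leq l$. Take $s_k'=s_{k,l(k)}$ with $l(k)\rightarrow\infty$ slowly. The Poincar\'e distance from $s_k$ to $s_k'$ tends to zero, which proves ii).

Finally, $-\log\|\Omega\|^2$ is plurisubharmonic off $D$ and is $O(\log(2+\max y_i))$, so it extends plurisubharmonically across $D$. It equals $-\infty$ at the general points of an infinite $D_i$, hence on all of $D_i$. By upper semicontinuity, $\|\Omega\|\rightarrow\infty$ along any disc centered on $D_i$. The canonical extension commutes with pull-back, so Wang's criterion gives the last assertion.
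\end{proof}

\subsection{Semistable families and the skeleton}

For the rest of Section 3, $f$ is induced by a \emph{semistable family}. This is a morphism $\pi:\X\rightarrow S$ of smooth projective varieties, with a line bundle $\mathcal L$ on $\X$, which is a smooth family of polarized Calabi-Yau manifolds over $S\setminus D$. The divisor $E=\pi^*D=\sum E_j$ is required to be reduced with simple normal crossings. Also, each point of $\pi^{-1}(o)$ is the center of coordinates $(z,u,w)$ in which
\begin{equation}\label{chart}
t_i=\prod_{j\in J_i}z_j\quad(1\leq i\leq r),\qquad E_j=\{z_j=0\},
\end{equation}
with disjoint sets $J_i$. All coordinates can be taken to be rational functions.

Fix $o\in D$. Cover $\pi^{-1}(o)$ by finitely many small coordinate polydiscs, called charts, whose coordinates remain valid on much larger polydiscs. Let $U$ be a sufficiently small polydisc around $o$, so that the charts cover $\pi^{-1}(\overline U)$ and each of them maps onto a neighborhood of $\overline U$. Choose a section $\Omega$ of $K_{\X/S}$ near $\pi^{-1}(o)$ with divisor $\sum b_jE_j$, such that over each $D_i$ the least $b_j$ is $0$.

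Let $I\subset\{1,\dots,r\}$. An \emph{$I$-stratum} is a connected component $Y$ of $\pi^{-1}(U)\cap\bigcap_{j\in J}E_j$, where $J=\bigsqcup_{i\in I}J_i$ and $J_i$ is a nonempty set of components over $D_i$. It is proper and flat over $D_I\cap U$ with reduced fibers. Its Stein factorization is therefore \'etale, and its fibers are connected. Call $Y$ \emph{essential} if $b_j=0$ for all $j\in J$.

For $a\in\mathbb R^I_{>0}$, attach to $Y$ the cell
$$\prod_{i\in I}\Big\{x\in\mathbb R_{\geq0}^{J_i}:\sum_{j\in J_i}x_j=a_i\Big\}.$$
These cells form a finite connected complex $\Sigma_a$, with path metric $\dist$. The essential cells form a subcomplex $\Sk_a$. Its homeomorphism type is independent of $a$, as one sees by scaling the factors.

Restrict the family to the curve on which $t_i=t$ for $i\in I$ and the other coordinates are general constants. This gives a toroidal model with dual complex $\Sigma_{(1,\dots,1)}$, on which the weight of $\Omega$ is $\sum b_jx_j$. So $\Sk_{(1,\dots,1)}$ is the essential skeleton of this one-parameter degeneration (cf. \cite{NX,BM}).

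\begin{lemma}\label{mmp}
\begin{itemize}
\item[i)] If $I\subset I'$, every essential $I$-stratum contains an essential $I'$-stratum.
\item[ii)] All maximal cells of $\Sk_a$ have the same dimension $m(I)$.
\item[iii)] Let $s\in D_I\cap U$ lie on no other component of $D$. Then $\int_{Y_s}|\mathrm{Res}_Y\Omega|^2$ is the same for all minimal essential $I$-strata $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Pass to an \'etale neighborhood of $o$ over which the strata are algebraic. Over the base we have $K_\X+E\sim\sum b_jE_j$. This effective divisor is vertical and omits a component over each $D_i$, i.e. it is very exceptional. By \cite[Theorem 1.8]{Bi}, a relative minimal model program contracts it and ends with a dlt pair $(\X',E')$ for which $K_{\X'}+E'$ is relatively trivial.

The program is an isomorphism off the support of $\sum b_jE_j$, and is crepant for $(\X,E-\sum b_jE_j)$. So the log canonical centers of $(\X',E')$ correspond to the essential strata. Each center meets the preimage of every $D_i$, which is a union of components of $E'$. Intersections of centers are unions of centers, and i) follows.

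Apply \cite[Theorem 4.40]{Ko} at the generic point of $D_I$. It says that the minimal centers whose images contain $D_I$ are $\mathbb P^1$-linked. By i), these are the minimal essential $I$-strata. Thus any two of them are joined by a chain in which consecutive members are, birationally over $D_I$, the two polar sections of a residue of $\Omega$ on a $\mathbb P^1$-bundle. They have the same dimension, and their residues agree up to sign. This proves ii) and iii).
\end{proof}

Fix $I\neq\emptyset$ and $a\in\mathbb R^I_{>0}$, and put $m=m(I)$. Let $\mu_a$ be the probability measure on $\Sk_a$ which is the same multiple of Lebesgue measure $dx$ on every maximal cell; here one $x_j$ is omitted from each $J_i$.

A \emph{sequence of weight $a$} consists of points $s_k\in U\setminus D$ converging to some $s_\infty\in U$, and numbers $T_k\rightarrow\infty$, such that $y_i(s_k)/T_k\rightarrow a_i$ for $1\leq i\leq r$. Given one, put $X_k=X_{s_k}$ and $\omega_k=T_k^{-1}\omega_{s_k}$. The probability measure $\mu_k$ of $\omega_k$ is proportional to $|\Omega_{s_k}|^2$. Define $\Log_k:X_k\rightarrow\Sigma_a$ by choosing measurably a chart at each point and setting
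$$x_j=a_i\log|z_j|/\log|t_i|,\qquad j\in J_i,\ i\in I.$$
Another choice changes $\Log_k$ by $O(1/T_k)$. From now on constants are independent of $k$.

\begin{lemma}\label{measure}
$(\Log_k)_*\mu_k$ converges weakly to $\mu_a$.
\end{lemma}

\begin{proof}
We extend the computation of \cite{BJ}. After passing to a subsequence and renumbering, $y_1\geq\dots\geq y_r\geq y_{r+1}:=1$ and $I=\{1,\dots,q\}$. Put $m_i=m(\{1,\dots,i\})$ and $V=\prod_{i=1}^r(y_i/y_{i+1})^{m_i}$.

In a chart, $|\Omega_{s_k}|^2$ is the product of a smooth positive function on the chart, of $\prod|z_j|^{2b_j}$, and of the measure which is Haar in $z$ and Lebesgue in $u$. Let $\gamma_i+1$ be the number of $j\in J_i$ with $b_j=0$, and let $\gamma_i^+=\max(\gamma_i,0)$. Using polar coordinates, the mass of the chart is at most a constant times
$$\prod_iy_i^{\gamma_i^+}=\prod_i(y_i/y_{i+1})^{\gamma_1^++\dots+\gamma_i^+}.$$
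It is comparable to this product if all $\gamma_i\geq0$. It is $O(e^{-cT_k})$ if $\gamma_i=-1$ for some $i\in I$.

Lemma \ref{mmp} i) gives $\gamma_1^++\dots+\gamma_i^+\leq m_i$. It also allows us to choose a decreasing chain of minimal essential $\{1,\dots,i\}$-strata, $1\leq i\leq r$. In a chart meeting the last of these, all $\gamma_i\geq0$, and all these inequalities are equalities by Lemma \ref{mmp} ii). So the total mass is comparable to $V$.

Since $y_q/y_{q+1}\rightarrow\infty$, a chart has mass $o(V)$ unless it meets a minimal essential $I$-stratum $Y$. In such a chart, the equations $z_j$ of $Y$ tend to zero outside a set of mass $o(V)$. The other $z_j$ over $D_1,\dots,D_q$ have $b_j>0$, and their $x_j$ tend to zero outside a set of mass $o(V)$. Hence, for a continuous function $\chi$ supported in the chart,
$$(\Log_k)_*(\chi|\Omega_{s_k}|^2)=c\,T_k^m\Big(\int_{Y_{\bar s_k}}\chi\,|\mathrm{Res}_Y\Omega|^2\Big)dx+o(V)$$
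in the weak sense. Here $dx$ is Lebesgue measure on the cell of $Y$, $c$ depends only on $m$ and $n$, and $\bar s_k$ is obtained from $s_k$ by setting $t_i=0$ for $i\in I$. Sum over a partition of unity and use Lemma \ref{mmp} iii).
\end{proof}

The proof shows that $\int|\Omega_s|^2$ is comparable to $y_i^{m(\{i\})}$ on a general disc transversal to $D_i$. Wang's criterion and Lemma \ref{mmp} i) therefore give
\begin{equation}\label{positive}
m(I)\geq1\quad\text{if some }D_i,\ i\in I,\text{ is infinite.}
\end{equation}

\subsection{Limits of functions}

Fix a Hermitian metric on the relative logarithmic tangent bundle of $\X$. On $X_k$ it is uniformly equivalent, in each chart, to the flat metric $\sum|d\log z_j|^2+|du|^2$. Let $Q(p)$ be the ball around $p\in X_k$ of a fixed small radius in this metric. The density of $\mu_k$ varies by a bounded factor on $Q(p)$. For a function $v$, let $\bar v(p)$ be its mean over $Q(p)$. Degrees of curves refer to a fixed projective embedding of $\X$.

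\begin{lemma}\label{holder}
Let $v$ be a Lipschitz function on $X_k$ such that
\begin{equation}\label{tame}
\int_\Gamma dv\wedge d^cv\leq\Lambda\deg\Gamma/T_k\quad\text{for every curve }\Gamma\subset X_k.
\end{equation}
Then $\fint_{Q(p)}|v-\bar v(p)|^2\leq C\Lambda/T_k$, and
$$|\bar v(p)-\bar v(q)|^2\leq C\Lambda\big(\dist(\Log_kp,\Log_kq)+\eps_k\big),$$
where $\eps_k\rightarrow0$ is independent of $v,p,q$.
\end{lemma}

\begin{proof}
In a chart, omit one $z_j$ from each $J_i$ to get coordinates on $X_k$. The \emph{box} at $p$ is the product of the annuli $\frac12<|z_j/z_j(p)|<2$ with a fixed polydisc in $u$. It contains $Q(p)$ and has comparable volume.

Consider the coordinate discs in $u$, and the orbits of the actions $(z_j,z_{j'})\mapsto(\tau z_j,\tau^{-1}z_{j'})$ with $j,j'$ in the same $J_i$. Each is obtained by fixing $n-1$ rational functions from a finite list. So each is open in a curve of bounded degree, and the Dirichlet integral of $v$ on it is at most $C\Lambda/T_k$. By the Poincar\'e inequality in each factor, the variance of $v$ on a box is at most $C\Lambda/T_k$. This proves the first claim, and allows us to replace $\bar v$ by means over boxes.

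Along an orbit, the circle mean of $v$ changes by at most $C(\Lambda|\log|\tau||/T_k)^{1/2}$, by the Cauchy-Schwarz inequality. The same then holds for means over boxes. If $p,q$ lie in one chart, at most $n$ such moves take the box at $p$ to the box at $q$, with each $|z_j|$ changing monotonically. The moves with $i\notin I$ have $|\log|\tau||\leq y_i=o(T_k)$. This proves the second claim within a chart.

Now let $x$ lie in the cell of a stratum $Y$. The fiber $Y_{s_\infty}$ is connected. So any two charts meeting $Y$ are joined by a chain of charts which overlap at points of $Y_{s_\infty}$. For large $k$, each overlap contains a point of $X_k$ whose image is within $O(1/T_k)$ of $x$. We can therefore change charts over $x$ with an error $C(\Lambda\eps_k)^{1/2}$. Two points of $\Sigma_a$ are joined by a shortest path consisting of boundedly many segments in cells, and the claim follows.
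\end{proof}

Let $v_k$ be uniformly bounded and satisfy \eqref{tame} with a fixed $\Lambda$. By the Arzel\`a-Ascoli argument, a subsequence has a \emph{limit} $\hat v\in C^{1/2}(\Sigma_a)$, meaning that $\bar v_k-\hat v\circ\Log_k\rightarrow0$ uniformly. Covering $X_k$ by balls $Q(p)$ with bounded overlap, we also get $v_k-\hat v\circ\Log_k\rightarrow0$ in $L^2(\mu_k)$.

We use this for two classes of functions. First, a function which is $1$-Lipschitz for $\omega_k$ satisfies \eqref{tame} with $\Lambda=C$, because $\int_\Gamma\omega_k=\mathcal L\cdot\Gamma/T_k$.

Second, fix a smooth metric $|\cdot|$ on $\mathcal L$ over $\X$, with curvature $\theta$, and put
$$\mathcal H_k=\{\varphi\in C^\infty(X_k):T_k^{-1}\theta+dd^c\varphi\geq0\}.$$
For $\varphi\in\mathcal H_k$ we have $\int_\Gamma|dd^c\varphi|\leq C\deg\Gamma/T_k$. Integration by parts gives \eqref{tame} with $\Lambda=C\osc\varphi$. The sub-mean value inequality on a polydisc inside $Q(p)$, together with Lemma \ref{holder}, gives
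\begin{equation}\label{submean}
\varphi\leq\bar\varphi+C\big((1+\osc\varphi)/T_k\big)^{1/2}.
\end{equation}

Replacing $\mathcal L$ by a power only rescales the metrics. So we assume that on the fibers over $S\setminus D$ it is very ample, projectively normal and without higher cohomology. Let $e_0,\dots,e_M$ generate $\pi_*\mathcal L$ on an affine neighborhood of $\overline U$. Their common zeros lie in $E$. By the Nullstellensatz,
$$\varphi_k^0=T_k^{-1}\log\sum|e_i|^2\in\mathcal H_k$$
is uniformly bounded. Write $\omega_k=T_k^{-1}\theta+dd^c\varphi_k$ with $\int\varphi_k\,d\mu_k=0$.

\begin{lemma}\label{bounds}
\begin{itemize}
\item[i)] $\diam(X_k,\omega_k)\leq C$ and $|\varphi_k|\leq C$.
\item[ii)] Along a subsequence, the limits of bounded sequences in $\mathcal H_k$ have differences which separate the points of $\Sigma_a$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be the distance from an endpoint of a diameter. Its variance for $\mu_k$ is bounded by Lemma \ref{holder}, and is at least $c\diam^2$ by the Bishop-Gromov inequality. This bounds the diameter. Next, \eqref{submean} and Lemma \ref{holder} give $\sup\varphi_k\leq C(1+\osc\varphi_k)^{1/2}$. The function $u=\varphi_k^0-\varphi_k$ is $\omega_k$-plurisubharmonic, and \eqref{super} applied to $\sup u-u$ gives $\inf\varphi_k\geq-C$. These two bounds imply i).

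For ii), let $\mathfrak a$ be the ideal of some $E_j$ or of an $I$-stratum $Y$. Choose a line bundle $\mathcal A$ such that $\mathcal A$ and $\mathfrak a\otimes\mathcal A$ are generated by finitely many sections near $\pi^{-1}(\overline U)$. Choose $l$ and finitely many sections of $\mathcal L^l\otimes\mathcal A^{-1}$ with no common zero off $E$. Multiplying, we get two systems of sections of $\mathcal L^l$. They give two bounded sequences in $\mathcal H_k$ with difference $(lT_k)^{-1}\log|\mathfrak a|^2+o(1)$.

For $E_j$ the limit of the difference is $-2x_j/l$. For $Y$ it is $-2\min_{j\in J}x_j/l$ on the cells containing the cell of $Y$, and zero elsewhere. These functions determine the coordinates of a point and the open cell containing it.
\end{proof}

\subsection{The limit of the energy}

For each minimal essential $I$-stratum $Y$, choose a general point of a component of $Y_o$. We may assume that a chart centered there belongs to our atlas. In this chart the $z_j$ over the $D_i$, $i\in I$, are exactly the equations of $Y$, and $|J_i|=1$ for $i\notin I$.

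Trivialize $\mathcal L$ on this chart. A section $e$ of $\mathcal L^l$ has a unique expansion
$$e=\sum\lambda_{Y\beta\gamma}(e)z^\beta u^\gamma.$$
Here $\beta\in\prod_{i\in I}\mathbb Z_{\geq0}^{J_i}$ has a zero entry in each $J_i$, and the coefficients are holomorphic functions on $U$. On a single smooth fiber this is the Laurent expansion. So the $\lambda_{Y\beta\gamma}$ are also linear functionals on $H^0(X_k,\mathcal L^l)$.

Let $\K$ be the countable field of meromorphic functions on $U$ generated by the following holomorphic functions:
\begin{itemize}
\item the $t_i$, and the coefficients $\lambda_{Y\beta\gamma}(e)$ of all monomials $e$ in $e_0,\dots,e_M$;
\item the coefficients, with denominators cleared, of the Chow form of $X_s$, for every basis of monomials of every $H^0(X_s,\mathcal L^l)$ with $s$ general.
\end{itemize}
A sequence of weight $a$ is \emph{generic} if $|g(s_k)|^{1/T_k}\rightarrow|g|_a$ for all $g\in\K$. Two generic sequences may converge to different points of $U$.

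Let $\E_k$ be the Monge-Amp\`ere energy on $\mathcal H_k$. Its derivative at $\varphi$ is the probability measure proportional to $(T_k^{-1}\theta+dd^c\varphi)^n$, and we normalize $\E_k(\varphi_k^0)=0$. It is increasing and concave, and $\E_k(\varphi+c)=\E_k(\varphi)+c$. For a smooth positive probability density $h_k$ on $(X_k,\mu_k)$, put
$$\E_k^*(h_k)=\sup_{\varphi\in\mathcal H_k}\Big(\E_k(\varphi)-\int\varphi h_k\,d\mu_k\Big).$$

\begin{proposition}\label{energy}
Let $h\in C(\Sigma_a)$, and suppose $h_k-h\circ\Log_k\rightarrow0$ uniformly. Along a generic sequence of weight $a$, $\E_k^*(h_k)$ converges. The limit is the same for all generic sequences of weight $a$ in $U$.
\end{proposition}

\begin{proof}
Consider two generic sequences, possibly equal, and mark the objects belonging to the second by primes. It suffices to prove
\begin{equation}\label{compare}
\limsup\E_k^*(h_k)\leq\liminf\E_k'^{\,*}(h_k').
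\end{equation}
The supremum $\E_k^*(h_k)$ is attained at the solution $\phi_k$ of the Monge-Amp\`ere equation with measure $h_k\mu_k$; we normalize it to have mean zero. By Lemma \ref{bounds}, the Sobolev and Poincar\'e constants of $(X_k,\omega_k,\mu_k)$ are uniformly bounded. So Yau's $C^0$ estimate bounds $\phi_k-\varphi_k$, and hence $\phi_k$. Pass to a subsequence which realizes the upper limit and along which $\phi_k$ has a limit $\hat\phi$.

Fix $l\geq n+2$. We construct bounded sequences $\psi_k\in\mathcal H_k$ and $\psi_k'\in\mathcal H_k'$ such that, with $C$ independent of $l$:
\begin{itemize}
\item[(a)] every subsequential limit of $\psi_k'$ is at most $\hat\phi+C/l$ on $\Sk_a$;
\item[(b)] $\phi_k\leq\psi_k+C/l+o(1)$ uniformly on $X_k$;
\item[(c)] $\E_k(\psi_k)$ and $\E_k'(\psi_k')$ converge to the same number $\E_\infty$.
\end{itemize}
By Lemma \ref{measure}, the left side of \eqref{compare} is then at most $\E_\infty-\int\hat\phi h\,d\mu_a+C/l$, and the right side is at least $\E_\infty-\int\hat\phi h\,d\mu_a-C/l$. Letting $l\rightarrow\infty$ finishes the proof.

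\emph{Construction.} Let $V_l$ be the $\K$-span of the monomials of degree $l$. Their coefficients lie in $\K$, so $\dim_\K V_l=N:=h^0(X_k,\mathcal L^l)$. Consider all pairs
$$(\lambda,c)=\big(\lambda_{Y\beta\gamma},\ e^{-\beta\cdot x-l\hat\phi(x)/2}\big),\qquad x\text{ in the open cell of }Y.$$
For $N$ such pairs, form $|\det(\lambda_1,\dots,\lambda_N)|_a\,c_1\cdots c_N$, using a fixed basis of monomials. These numbers are bounded and not all zero. Choose $N$ pairs for which the number is at least half of the supremum. Let $\vartheta_1,\dots,\vartheta_N\in V_l$ be dual to $\lambda_1,\dots,\lambda_N$. Cramer's rule gives
\begin{equation}\label{cramer}
|\lambda(\vartheta_i)|_a\,c\leq2c_i\quad\text{for every pair }(\lambda,c).
\end{equation}
For large $k$ the $\vartheta_i$ restrict to a basis on $X_k$. Put
$$\psi_k=\frac1{lT_k}\log\sum_ic_i^{-2T_k}|\vartheta_i|^2,$$
and define $\psi_k'$ by the same formula on $X_k'$. The $\vartheta_i$ and the monomials are $\K$-linear combinations of each other, so both sequences are bounded.

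\emph{Proof of} (a). Let $x$ lie in the open cell of $Y$. Let $p_k\in X_k'$ lie in the chart of $Y$, with $\Log_k'p_k\rightarrow x$. Write $\vartheta_i$ as a holomorphic section divided by a holomorphic function in $\K$. The numerator is bounded by a multiple of finitely many of its monomials in $z$, and the denominator is controlled by genericity. With \eqref{cramer} this gives
$$\limsup|\vartheta_i(p_k)|^{1/T_k'}\leq\max_{\beta,\gamma}|\lambda_{Y\beta\gamma}(\vartheta_i)|_a\,e^{-\beta\cdot x}\leq2c_ie^{l\hat\phi(x)/2}.$$
So (a) holds on the open maximal cells, and by continuity on $\Sk_a$.

\emph{Proof of} (b). For each $p\in X_k$ there is $e\in H^0(X_k,\mathcal L^l)$ with
\begin{equation}\label{ot}
1=\int|e|^2e^{-lT_k\phi_k}d\mu_k\leq e^{CT_k}|e(p)|^2e^{-lT_k\phi_k(p)}.
\end{equation}
To see this, apply the Ohsawa-Takegoshi-Manivel theorem \cite{De} to $\mathcal L^l$-valued $n$-forms, with the weight $T_k((l-n-1)\phi_k+(n+1)\varphi_k^0)$. Extend from the zero set of $n$ general orthonormal linear forms in the $e_i$ which vanish at $p$, prescribing the value zero at the other points of this set. If the forms are nearly tangent to $X_k$ at $p$, the constant is at most $C(n)\,|\Omega_{s_k}|^2/\omega_{FS}^n(p)$, where $\omega_{FS}=\theta+T_kdd^c\varphi_k^0$. This ratio is at most $e^{CT_k}$ by the Nullstellensatz, since the fibers over $S\setminus D$ are embedded. Changing the weight to $lT_k\phi_k$ and normalizing the measure cost another factor $e^{CT_k}$, with $C$ independent of $l$. This proves \eqref{ot}.

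Let $Y,\beta,x$ be the data of the pair $(\lambda_i,c_i)$. Take boxes in the chart of $Y$ whose images under $\Log_k$ tend to $x$. On them $\phi_k\leq\hat\phi(x)+o(1)$ by \eqref{submean}. The density of $\mu_k$ there is at least $e^{-o(T_k)}$, because $Y$ is essential and $y_j=o(T_k)$ for $j\notin I$. Distinct monomials are orthogonal on a box, so \eqref{ot} gives
$$|\lambda_i(e)|\leq c_i^{-T_k}e^{o(T_k)},$$
uniformly in $p$. Since $e=\sum\lambda_i(e)\vartheta_i$ on $X_k$, we get $|e|^2\leq e^{lT_k\psi_k+o(T_k)}$. Inserting this in \eqref{ot} proves (b).

\emph{Proof of} (c). Among the bases of $V_l$ made of monomials, choose one whose determinant has the largest $|\cdot|_a$. Every monomial has coordinates with $|\cdot|_a\leq1$ in this basis. So the Fubini-Study potential of the basis differs from $\varphi_k^0$ by $o(1)$.

Let $R_k$ be the Chow form of $X_k$ for this basis, and $\widetilde R_k$ its transform under the change to the basis $c_i^{-T_k}\vartheta_i$. The Chow norm formula for the energy \cite{ZhS,Pa} gives
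$$\E_k(\psi_k)=\frac{\log\|\widetilde R_k\|^2-\log\|R_k\|^2}{(n+1)\,l^{n+1}(\mathcal L^n\cdot X_k)\,T_k}+o(1).$$
Here $\|\cdot\|$ is the Mahler measure. Up to factors independent of $k$, it is the largest modulus of a coefficient. Each coefficient of $R_k$ or $\widetilde R_k$ has the form $g(s_k)b^{T_k}$, where $g\in\K$ and $b>0$ are the same for both sequences. Genericity gives (c).
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{main2}}

In the next two lemmas we keep the setting of Sections 3.2--3.4.

\begin{lemma}\label{homeo}
Every sequence of weight $a$ has a subsequence along which $(X_k,\omega_k,\mu_k)$ converges, in the measured Gromov-Hausdorff sense, to $(\Sk_a,d,\mu_a)$. Here $d$ is a metric inducing the topology of $\Sk_a$. The approximating maps $\iota_k$ satisfy $\dist(\iota_k,\Log_k)\rightarrow0$ in $\mu_k$-probability.
\end{lemma}

\begin{proof}
By Lemma \ref{bounds}, a subsequence converges to a compact space $(Z,d)$, with Borel approximating maps $\iota_k$. For $z\in Z$ choose $p_k^z\in X_k$ converging to $z$, and let $v_k^z$ be the distance from $p_k^z$. By a diagonal argument and equicontinuity in $z$, we may assume that every sequence $v_k^z$ has a limit $\hat v^z$.

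Given $x\in\Sigma_a$, the variance bound of Lemma \ref{holder} provides points $q_k$ with $\Log_kq_k\rightarrow x$ and $v_k^z(q_k)\rightarrow\hat v^z(x)$ for all $z$. These points converge to a point $\Pi(x)\in Z$, characterized by $d(z,\Pi(x))=\hat v^z(x)$. It follows that
$$d(\Pi(x),\Pi(x'))\leq C\dist(x,x')^{1/2},$$
and that $d(\iota_k,\Pi\circ\Log_k)\rightarrow0$ in probability. By Lemma \ref{measure}, the limit measure on $Z$ is $\Pi_*\mu_a$. It has full support by the Bishop-Gromov inequality, so $\Pi(\Sk_a)=Z$. It remains to show that $\Pi$ is injective on $\Sk_a$.

Suppose $x,x'\in\Sk_a$ and $\Pi(x)=\Pi(x')=z$. Let $\psi_k\in\mathcal H_k$ be bounded. The functions $u_k=\psi_k-\varphi_k$ are bounded and $\omega_k$-plurisubharmonic; let $\hat u$ be their limit along a subsequence. By Lemma \ref{bounds} ii) and symmetry, it suffices to prove $\hat u(x')\leq\hat u(x)$.

Let $r_0$ bound all the diameters, and put $r_j=2^{-j}r_0$. Let $M_{k,j}$ be the maximum of $u_k$ on $\overline B_{r_j}(p_k^z)$. We may assume that $M_{k,j}\rightarrow M_j$ for every $j$. The variance bound gives points converging to $z$ at which $u_k$ tends to $\hat u(x')$. Hence $M_j\geq\hat u(x')$. Put
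$$\eta_j=r_j^2+\sum_{i=1}^j2^{i-j}(M_{i-1}-M_i).$$
The sequence $M_j$ is decreasing and bounded, so $\sum\eta_j<\infty$. Also $M_i-M_j\leq2^{j-i}\eta_j$ for $i\leq j$.

Fix $j$. For large $k$, the last inequality shows that $u_k$ satisfies the hypothesis of Proposition \ref{skoda} at a point where $M_{k,j}$ is attained, with $r=3r_j$ and $\eta=C\eta_j$. We apply the proposition to
$$A_k=\{q\in B_{r_j}(p_k^z):u_k(q)\leq\hat u(x)+r_j\}.$$
Both $\Pi$ and $\hat u$ are H\"older continuous with exponent $1/2$. So, up to a set of measure $o(1)$, $A_k$ contains the preimage under $\Log_k$ of the ball of radius $cr_j^2$ around $x$. The point $x$ lies in a closed essential cell of dimension $m$, by Lemma \ref{mmp} ii). Lemma \ref{measure} thus gives $\liminf_k\mu_k(A_k)\geq cr_j^{2m}$. We conclude that
$$\hat u(x')\leq M_j\leq\hat u(x)+r_j+C(1+j)\eta_j,$$
with $C$ independent of $j$. Since $\sum\eta_j<\infty$, we have $\liminf j\eta_j=0$. Hence $\hat u(x')\leq\hat u(x)$.
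\end{proof}

\begin{lemma}\label{unique}
The metric $d$ is the same for all subsequences of all generic sequences of weight $a$ in $U$.
\end{lemma}

\begin{proof}
Let $h\in C(\Sigma_a)$ with $\int h\,d\mu_a=0$. Choose smooth $h_k$ of mean zero with $h_k-h\circ\Log_k\rightarrow0$ uniformly. Let $G_k$ be the inverse of $-\Delta$ on the functions of mean zero on $(X_k,\omega_k)$. The diameter bound gives $\|G_kh_k\|_\infty\leq C$.

For small $|\eps|$, solve $(\omega_k+dd^cu_\eps)^n=(1+\eps h_k)\omega_k^n$. The arithmetic-geometric mean inequality gives $\Delta u_\eps-\eps h_k\geq-C\eps^2$. The left side has mean zero, so its norm in $L^1(\mu_k)$ is at most $C\eps^2$. Pairing it with $G_kh_k$ yields
\begin{align*}
\frac d{d\eps}\E_k^*(1+\eps h_k)&=-\int(\varphi_k+u_\eps)h_k\,d\mu_k\\
&=-\int\varphi_kh_k\,d\mu_k+\eps\int h_kG_kh_k\,d\mu_k+O(\eps^2),
\end{align*}
uniformly in $k$. Therefore
$$\int h_kG_kh_k\,d\mu_k=\frac{\E_k^*(1+\eps h_k)+\E_k^*(1-\eps h_k)-2\E_k^*(1)}{\eps^2}+O(\eps).$$
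Let $k\rightarrow\infty$ and then $\eps\rightarrow0$. By Proposition \ref{energy}, the left side has a limit which is independent of the generic sequence.

Under measured Gromov-Hausdorff convergence with a lower Ricci bound, the eigenvalues and eigenfunctions converge to those of the limit space \cite[Section 7]{CC3}. By the last assertion of Lemma \ref{homeo}, the above limit is thus $\int hG_dh\,d\mu_a$, where $G_d$ is the Green operator of $(\Sk_a,d,\mu_a)$. So two limit metrics $d,d'$ have the same Green operator on $L^2(\mu_a)$, and hence the same heat semigroup.

The inequalities \eqref{heat} pass to the limit for continuous $u,v$. Use the lower bound for $d$ and the upper bound for $d'$, and let $t\rightarrow0$ and then $\eps\rightarrow0$. Shrinking the supports of $u$ and $v$ to two points gives $d'\leq d$. By symmetry $d'=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
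A map from a dense subset of a metrizable space to a metric space extends continuously as soon as it has a limit along every convergent sequence. So i) follows from Lemma \ref{move} i) and Proposition \ref{wp}; note that the latter also shows that the diameters stay bounded. The first assertion of the theorem will follow from i)--iii), since all the limits have positive diameter.

We prove ii) and iii) first for a semistable family. Let $a\in\mathcal D(D^\infty)$. For a point $o$ of its stratum, choose $U$ and $\K$ as in Section 3. Suppose that $s_k$ converges to $a$, and also to a point of $U$. By Lemma \ref{move} ii) and Proposition \ref{wp}, we may replace it by a generic sequence of weight $a$ without changing the rescaled limits. By Lemmas \ref{homeo} and \ref{unique}, the rescaled fibers converge to a space which depends only on $U$ and $a$.

The stratum is connected, so this space depends only on $a$. The stratum is also compact, so every sequence converging to $a$ has the same limit. This proves ii). Assertion iii) follows from Lemma \ref{homeo} and \eqref{positive}, because there are finitely many strata.

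In general, $f$ is induced by a family on a generically finite cover. We apply semistable reduction, in the form which leaves the smooth general fibers unchanged; see \cite{ATW} and \cite[Theorem 4.7 and the remarks after it]{ALT}. It gives a generically finite surjection $\varrho:S'\rightarrow S$ and a semistable family over $(S',D')$ inducing $f\circ\varrho$, with $\varrho^{-1}(S\setminus S^*)\subset D'$. Let $S''\rightarrow S'$ be a projective model of the Galois closure of $S'$ over $S$. Let $k_0\subset\mathbb C$ be a countable algebraically closed field over which these varieties, maps and divisors are defined.

Given $a$, fix an extension $|\cdot|''$ of $|\cdot|_a$ from $k_0(S)$ to $k_0(S'')$. Let $s_k\rightarrow a$. It suffices to find a subsequence whose limit is determined by $|\cdot|''$. So we may assume that $s_k$ converges in $S$. By Lemma \ref{move} ii) and Proposition \ref{wp}, we may also assume that $|g(s_k)|^{1/T_k}\rightarrow|g|_a$ for all $g\in k_0(S)$.

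Lift $s_k$ to $s_k''\in S''$. Every $g\in k_0(S'')$ satisfies a monic equation over $k_0(S)$, so $|g(s_k'')|^{1/T_k}$ is bounded. Along a subsequence these numbers converge to a non-archimedean absolute value extending $|\cdot|_a$. The Galois group is transitive on such extensions. Changing the lifts, we may assume that the limit is $|\cdot|''$.

The images $s_k'\in S'$ then accumulate only on the center $W$ of $|\cdot|''$ in $S'$, which is irreducible. For a component $D_j'$ of $D'$ with local equation $t_j'$ at $W$, we have
$$y_j'(s_k')/T_k\rightarrow a_j':=-\log|t_j'|''.$$
If $a_i>0$, then some component $D_j'$ of $\varrho^{-1}(D_i)$ has $a_j'>0$. This component is infinite, by the last assertion of Lemma \ref{move}.

Hence $T'(s_k')/T_k$ has a positive limit, and $s_k'$ converges to a point of $\mathcal D(D'^\infty)$. Both limits are determined by $|\cdot|''$, and the stratum of this point maps into the stratum of $a$. Now ii) and iii) follow from the semistable case.
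\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We treat the finitely many components of $\M$ separately. Let $S^\circ$ be a component of the coarse moduli space of triples consisting of $(X,L)$ and a basis of $(H^n(X,\mathbb Z)/\text{torsion})\otimes\mathbb Z/3$. It is quasi-projective, and the given component of $\M$ is its quotient by a finite group $\Gamma$.

An automorphism of such a triple has finite order, so it acts trivially on $H^n(X,\mathbb C)$. By the local Torelli theorem it acts trivially on the deformation space. Therefore $S^\circ$ is locally isomorphic to the smooth deformation spaces, and the primitive cohomology descends to a variation of Hodge structures on $S^\circ$ (cf. \cite{Sz}).

Choose a $\Gamma$-equivariant smooth projective compactification $S$ with simple normal crossing boundary $D$. Then (H) holds. Put
$$\widehat{\mathcal M}^P=\widehat S/\Gamma,\qquad\mathcal N=(S\setminus D^\infty)/\Gamma,\qquad\mathcal B=\mathcal D(D^\infty)/\Gamma.$$
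Assertion i) is clear. The extension given by Theorem \ref{main2} is $\Gamma$-invariant by density, so it descends to a continuous map $\widehat{\NCY}$. Its image is compact and contains $\NCY(\M)$ as a dense subset, so it is $\overline{\NCY(\M)}$.

Assertion iii) is Theorem \ref{main2} iii). By Theorem \ref{main2} i), points of $\mathcal N$ map to rescaled elements of $\overline{\CY(\M)}$. Conversely, Theorem \ref{main2} ii) and iii) show that the diameter tends to infinity at $\mathcal B$. So a sequence on which $\CY$ converges accumulates only in $\mathcal N$. This proves ii).
\end{proof}

\section{Threefolds and hyperk\"ahler manifolds}

\begin{proof}[Proof of Corollary \ref{three}]
By Theorem \ref{main} and \cite{DS}, it suffices to consider an essential skeleton $\Sk$ of dimension $m\in\{1,2,3\}$. We use the following results of \cite{NX,KX}. The skeleton is a connected pseudomanifold with boundary, and for $m=2$ it is a surface, possibly with boundary. Its fundamental group is a quotient of $\pi_1(X)$, and $\dim H^i(\Sk,\mathbb C)\leq h^i(X,\mathcal O_X)$. For a simply connected threefold with $m=3$, it is homeomorphic to $S^3$.

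In our case $\pi_1(X)=1$, and $h^2(\mathcal O_X)=h^1(\mathcal O_X)=0$ by Serre duality. So $\Sk$ is an interval if $m=1$, and a disc if $m=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hk}]
By the Torelli theorem, $\mathcal M$ is Zariski open in an arithmetic quotient $\Gamma\backslash\mathbb D$ of a domain of type IV \cite{Ma}. The domain is irreducible since $b_2\geq6$. Take a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index. Let $(S,D)$ be a smooth projective toroidal compactification of $\Gamma'\backslash\mathbb D$ with simple normal crossing boundary, and let $S^*$ be the preimage of $\mathcal M$.

By the Fujiki relation, the tautological variation of weight two satisfies (H). The curvature of its Hodge bundle is a multiple of the complete Bergman metric, so $D^\infty=D$. By \cite[Theorem 2.1]{OO2}, $\widehat S$ is the adjoint Satake compactification of $\Gamma'\backslash\mathbb D$. Apply Theorem \ref{main2} and divide by $\Gamma/\Gamma'$.
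\end{proof}

\end{document}
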